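\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bg}{\mathbf g}
\newcommand{\bu}{\mathbf u}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\hb}{\mathsf b}
\newcommand{\sE}{\mathsf E}
\newcommand{\sN}{\mathsf N}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Assumptions}
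\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global existence with a physical vacuum boundary]{Global existence of expanding self-gravitating relativistic gases with a physical vacuum boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein--Euler system for a body of gas surrounded by vacuum. The squared sound speed vanishes like the distance to the free boundary, as it does at the surface of a star. We prove that dilute expanding configurations, with small compatible data on a hyperboloid, exist for all future time and have future causally geodesically complete metrics. The result holds for every adiabatic exponent $\gamma>1$, with vorticity and without symmetry. We also construct such data, exactly Schwarzschild outside a body of arbitrary smooth convex shape, and so obtain asymptotically flat, future complete solutions of the free boundary problem.
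\end{abstract}

\maketitle

\section{Introduction}

We study the long time motion of an isolated body of gas in general relativity. The metric $\bg$, the energy density $\rho$ and the unit timelike velocity $\bu$ satisfy
\begin{equation}\label{EE}
\Ric(\bg)=8\pi\left(\bT-\tfrac12(\tr_{\bg}\bT)\bg\right),\qquad
\dv_{\bg}\bT=0,\qquad \bT=(\rho+p)\bu_\flat\otimes\bu_\flat+p\bg .
\end{equation}
We write the equation of state in terms of the particle density $n$:
\begin{equation}\label{eos}
\rho=n\left(1+\mathsf e(n^{\gamma-1})\right),\qquad p=nH-\rho,\qquad H=\frac{d\rho}{dn},\qquad \gamma>1 .
\end{equation}
Here $\mathsf e$ is smooth near $0$, and $\mathsf e(0)=0<\mathsf e'(0)$. Throughout we put
\[
\alpha=\frac1{\gamma-1},\qquad \kappa=3(\gamma-1).
\]
The choices $\mathsf e(t)=\alpha Kt$ and $\mathsf e(t)=(1-Kt)^{-\alpha}-1$ give $p=Kn^\gamma$ and $p=K\rho^\gamma$. The gas fills a moving bounded region, and near its boundary we impose the \emph{physical vacuum condition}
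\begin{equation}\label{pv}
dp/d\rho\ \simeq\ \text{distance to the boundary}.
\end{equation}
Static polytropic stars of finite radius behave in this way. Under \eqref{pv} the pressure accelerates the boundary. The sound speed is not Lipschitz, so the local theory based on symmetric hyperbolic systems \cite{Re}, in which the boundary falls freely, does not apply.

For the classical Euler equations, local well-posedness under \eqref{pv} is due to Coutand and Shkoller \cite{CS} and to Jang and Masmoudi \cite{JM}. Global expanding solutions were found by Sideris \cite{Si} and shown to be stable in \cite{HJ1,SS}. Had\v zi\'c and Jang \cite{HJ2} added Newtonian gravity, and Parmeshwar, Had\v zi\'c and Jang \cite{PHJ} treated general small densities.

Much less is known in relativity. On a fixed Minkowski background there are a priori estimates \cite{JLM,HSS} and the local theory of Disconzi, Ifrim and Tataru \cite{DIT}. The global result closest to ours is that of Disconzi, Hu and Luo \cite{DHL}. It concerns spherically symmetric flows with $1<\gamma\le\frac53$, again on a fixed Minkowski background. For the coupled system \eqref{EE}, Makino \cite{Ma} constructed spherically symmetric solutions on finite time intervals. Local results without symmetry exist for elastic bodies \cite{AOS} and hard phase liquids \cite{MS}, whose density is positive at the boundary. The future stability theorem \cite{FOOW} for fluids near the Milne model assumes that the density is positive everywhere. See \cite{Di} for a survey.

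We prove future global existence for \eqref{EE}--\eqref{pv}, for all $\gamma>1$ and without symmetry. As far as we know, this is the first global existence theorem for the Cauchy problem of the Einstein equations with a physical vacuum boundary. The solutions are close to Minkowski space, with particles moving close to straight lines through one event.

We work in hyperbolic coordinates inside a light cone. Vacuum perturbations in this setting were studied in \cite{Fr,WY}, and on compact quotients in \cite{AM}. A modified wave gauge in the manner of Ringstr\"om \cite{Ri} turns the linearized vacuum equations into decoupled damped wave equations. Three difficulties remain.
\begin{enumerate}
\item[1.] The metric has only about $2+\alpha$ derivatives across the boundary, so we differentiate along vector fields tangent to it. The position of the boundary then enters the field equations, and the weighted fluid energies control it only with a loss of derivatives. We use the Nash--Moser theorem, as was done for liquids in \cite{Li,Tr} and globally in time for the vacuum equations in \cite{HV}. We apply it twice, first solving the field equations exactly for a given flow. The good unknown of Alinhac \cite{Al} then leaves no error term.
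\item[2.] The linearized pressure force controls only the divergence of the velocity. We add a term that vanishes by conservation of vorticity, and obtain a coercive symmetric system.
\item[3.] The sound speed tends to zero as the gas expands, so solving the equations for the normal derivatives gives bounds that grow in time. We obtain uniform bounds by freezing the coefficients at the boundary. For the frozen operator we use the observation of \cite{JM} that a normal derivative raises the exponent of the weight by one.
\end{enumerate}

Section \ref{s:main} states the results and Section \ref{s:red} derives the reduced equations. Section \ref{s:spaces} collects properties of the function spaces, and Section \ref{s:energy} proves the linear energy estimates. The reduced system is solved in Section \ref{s:iter}, and the main theorem is deduced in Section \ref{s:proof}. The Appendix constructs initial data.

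\section{The main results}\label{s:main}

Let $\hb$ be the metric of hyperbolic space $\HH$, with upper half space coordinates $x^i$. The interior of a future light cone in Minkowski space is $\R\times\HH$ with the metric $\tau^2\bar g$, where $\bar g=-ds^2+\hb$ and $\tau=\tau_0e^s$. We look for
\[
\bg=\tau^2g,\qquad g=\bar g+h .
\]
We identify $h$ with its components in the frame $\pa_s,\,x^3\pa_i$, whose connection coefficients are constant. Derivatives along this frame are written $\pa h$, and $\nabla$ denotes spatial derivatives.

Fix a bounded open set $\Omega\subset\HH$ with smooth boundary, not necessarily connected. Fix $w\in C^\infty(\overline\Omega)$ with $w>0$ in $\Omega$, and $w=0$, $dw\ne0$ on $\pa\Omega$. The flow lines are $s\mapsto X(s,y)=(s,\eta(s,y))$, $y\in\Omega$. With $g$ evaluated at $X$, set
\begin{equation}\label{lag}
\begin{gathered}
v=\pa_s\eta,\qquad N=\sqrt{-g(\pa_sX,\pa_sX)},\qquad \cJ=N^{-1}\sqrt{|\det g|}\,\det(\pa_a\eta^i),\\
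\bu=(\tau N)^{-1}\pa_sX,\qquad n=\varepsilon^\alpha e^{-3s}w^\alpha\cJ^{-1},
\end{gathered}
\end{equation}
where $\det g$ is taken in the coordinates $(s,x)$. Then $\dv_\bg(n\bu)=0$ holds identically. We put
\[
c^2=\varepsilon e^{-\kappa s},\qquad \sigma=\tau_0^2\varepsilon^\alpha,\qquad\text{so that}\qquad n^{\gamma-1}=c^2w\cJ^{-1/\alpha}.
\]
The independent parameters $\varepsilon,\sigma>0$ measure the initial squared sound speed and the initial ratio of mass to radius.

Let $r$ be a smooth function on $\HH$ which is positive in $\Omega$, negative outside $\overline\Omega$, constant near infinity, and equal to $w$ in $\Omega$ near $\pa\Omega$. We use coordinates $(r,y')$ in a collar of $\pa\Omega$. We extend $\eta-\mathrm{id}$ to $\HH$ by a fixed higher order reflection in $r$ and a cutoff, and write
\[
G=h\circ X,\qquad P=(\pa h)\circ X,\qquad U=(G,P).
\]
Our gauge condition is
\begin{equation}\label{gauge}
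\Upsilon:=\Gamma-2h(\pa_s,\cdot)-\theta=0,\qquad \Gamma=g\big(\tr_g(\nabla^g-\nabla^{\bar g}),\cdot\big),
\end{equation}
where $\theta(s,x)$ is a given smooth one-form, possibly zero.

Let $Z$ range over $\pa_s$ and finitely many smooth vector fields on $\HH$ that generate the fields tangent to $\pa\Omega$. Near infinity we take them to be constant combinations of the frame. We write $Z^I$ for a product of $|I|$ such fields. Fix $0<\nu<\min(\alpha,\frac12)$. The number $\mu=\mu(\gamma)\in(0,\frac14\min(1,\kappa)]$ is chosen in Section \ref{s:energy}.

\begin{defn}
Let $O=\Omega$ and $\beta\in\R$, or let $O=\HH$ and $\beta\in\{\nu-1,\nu,\nu+1\}$. Let $j$ be the least nonnegative integer larger than $\beta$. The space $\cH^\beta(O)$ is defined by the norms
\[
\|f\|_{\beta,k}=\sup_{s\ge-1} e^{\mu s}\sum_{|I|\le k}\sum_{i\le j}\big\||r|^{j-\beta-\frac12}Z^I\nabla^if(s)\big\|_{L^2(O)},\qquad k=0,1,\dots,
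\]
with derivatives taken in the sense of distributions on $O$. Omitting $e^{\mu s}$ defines $\cB^\beta$. Finally
\[
\cX^\beta=\{f\in\cH^\beta(\Omega):c^2f\in\cH^{\beta+1}(\Omega)\},
\]
with the sum of the two norms. The same symbols are used for functions given only for $s\ge0$.
\end{defn}

Thus $\beta$ acts as a H\"older exponent across the boundary, and the functions are smooth elsewhere.

\begin{defn}\label{d:data}
\emph{Compatible data} are functions $\eta_0-\mathrm{id}\in\cX^{1+\nu}$, $G_0\in\cH^{1+\nu}(\HH)$ and $\theta\in H^\infty(\R\times\HH)$, supported in $|s|\le1$, such that \eqref{EE} and \eqref{gauge} hold to infinite order at $s=0$ at all points off the boundary of the gas. Their size $\mathcal S_k$ is the sum of their norms of order $k$. We write $v_0=\pa_s\eta_0$.
\end{defn}

The Taylor series of $(\eta_0,G_0)$ at $s=0$ is determined by the Cauchy data and by $\theta$. So the definition asks that the constraints hold, and that the time derivatives computed from the equations be no more singular at the boundary than the data. Conditions of this kind also appear in \cite{AOS,MS}.

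\begin{thm}[Main result]\label{t:main}
Let $\gamma>1$, $\mathsf e$, $\Omega$, $w$ be as above and let $\delta_*>0$. There are $k_0$ and $\delta>0$ such that, for all compatible data with
\begin{equation}\label{small}
\varepsilon+\sigma+\mathcal S_{k_0}\le\delta,
\end{equation}
there exist $v\in\cX^{1+\nu}$ and $G\in\cH^{1+\nu}(\HH)$, equal to $(v_0,G_0)$ for $s\le0$, which solve \eqref{EE} and \eqref{gauge} on $[0,\infty)\times\HH$. Here $\eta=\mathrm{id}+\int_{-1}^sv$. Moreover:
\begin{enumerate}
\item[(a)] The solution is unique in this class on every finite time interval.
\item[(b)] The metric is $C^2$, and smooth off the free boundary. It is globally hyperbolic and future causally geodesically complete, and
\[
|h|+|\pa h|+|v|+|\nabla v|\le\delta_*e^{-\mu s}.
\]
\item[(c)] Condition \eqref{pv} persists, with $dp/d\rho\simeq\varepsilon e^{-\kappa s}w$ uniformly in $s$. As $s\to\infty$, $\eta(s)$ converges in $C^1(\overline\Omega)$ to an embedding, and $e^{3s}w^{-\alpha}\rho\circ X$ converges uniformly to a positive function.
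\end{enumerate}
The same $\delta$ works for all such weights in a $C^{k_0}$ neighborhood of $w$.
\end{thm}

\begin{rem}
The shape of $\Omega$ and the profile $w$ need not be close to any special configuration. We do not try to optimize $\mu$ or $k_0$.
\end{rem}

The next theorem supplies data. Let $v_*\in C^\infty(\overline\Omega)$, and consider the state $\eta=\mathrm{id}$, $v=v_*$ on the hyperboloid $s=0$ of Minkowski space. We call $v_*$ \emph{balanced} if the six charges of this state associated with the Lorentz group vanish. These are six linear conditions on the momentum density. They allow nonzero vorticity, and they hold for $v_*=0$.

\begin{thm}\label{t:data}
Let $\Omega$ be geodesically convex and let $w$ be as above. Let $\varepsilon$ be small, and let $v_*$ be balanced and small in $C^k$ for a sufficiently large $k$. For all small $\sigma>0$ there are a weight $w_\sigma$ and compatible data for it which satisfy \eqref{small}. At $s=0$ the gas fills $\Omega$, and outside $\Omega$ the metric agrees to infinite order with a Schwarzschild metric of positive mass. As $\sigma\to0$, we have $w_\sigma\to w$ in $C^\infty$ and $(\eta_0,v_0)|_{s=0}\to(\mathrm{id},v_*)$ in $C^2$.
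\end{thm}

\begin{cor}\label{c:af}
Each solution obtained from Theorems \ref{t:main} and \ref{t:data} is part of a future causally geodesically complete development of asymptotically flat initial data on $\R^3$.
\end{cor}

\section{The reduced system}\label{s:red}

\subsection{The field equations written as damped wave equations}
Define
\[
\mathcal P(h)=2\Ric(\bg)-\mathcal L_{\Upsilon^\sharp}g+2\Upsilon(\pa_s)g ,
\]
where the index is raised with $g$. The principal part of $\mathcal P$ is $-\Box_g$, acting on each component of $h$.

\begin{prop}\label{p:lin}
At $h=\theta=0$ we have $\mathcal P=0$ and
\begin{equation}\label{LG}
\mathcal P'=\pa_s^2+2\pa_s-\Delta_\hb+\mathcal V .
\end{equation}
Here $\mathcal V$ multiplies $h_{00}$, $h_{0i}$, the trace of $h_{ij}$ and its trace-free part by $4$, $2$, $4$ and $-2$ respectively. The quadratic form of $-\Delta_\hb+\mathcal V$ is equivalent to the squared $H^1(\HH)$ norm.
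\end{prop}

\begin{proof}
The conformal change gives
\[
\Ric(\bg)=\Ric(g)-2\,\mathrm{Hess}_gs+2ds^2-(\Box_gs+2|ds|_g^2)g .
\]
Put $Y=h(\pa_s,\cdot)^\sharp$. The linearizations of $2\Ric(g)$, $2\,\mathrm{Hess}_gs$, $\Box_gs$ and $|ds|_g^2$ are
\[
\Delta_Lh+\mathcal L_{\Gamma^\sharp}\bar g,\qquad \mathcal L_Y\bar g-\pa_sh,\qquad \Gamma(\pa_s),\qquad -h_{00},
\]
where $\Delta_L$ is the Lichnerowicz operator of $\bar g$. Hence $\mathcal P'=\Delta_L+2\pa_s+4$. On the four components, the curvature term of $\Delta_L$ is multiplication by $0,-2,0,-6$. This gives \eqref{LG}. For trace-free $k$, integration by parts yields Koiso's identity \cite{Ko}, here with covariant derivatives:
\[
\int|\nabla k|^2-3|k|^2=\int\tfrac12|\nabla_ik_{jl}-\nabla_jk_{il}|^2+|\dv k|^2\ge0 .
\]
The last assertion follows.
\end{proof}

Let $J$ be the Jacobian of $\eta$ with respect to the hyperbolic volume. By \eqref{lag}, the reduced field equations take the form
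\begin{equation}\label{I}
\cI:=J\,\mathcal P(h)\circ X-\Sigma=0,\qquad \Sigma=\sigma e^{-s}w^\alpha\left(\Theta_0+c^2w\Theta_1\right),
\end{equation}
with $\Sigma=0$ outside $\Omega$. The function $\Theta_0$ is smooth in $(y,\eta,v,G)$. It does not contain $\nabla\eta$, because $J/\cJ$ does not. The function $\Theta_1$ also depends smoothly on $\nabla\eta$ and $c^2w$.

By the transformation rule for a divergence, $J\,\mathcal P(h)\circ X$ is a scalar wave operator in divergence form applied to $G$, plus terms of lower order. Its coefficients contain at most first derivatives of $\eta$. We cut $\Sigma$ off in $-1\le s\le-\frac12$, so that it vanishes for $s\le-1$.

\subsection{The Euler equations written as a coercive system}
In this subsection repeated indices are summed from $1$ to $3$. Put
\[
\phi=e^sHN,\qquad V_i=N^{-2}g(\pa_i,\pa_sX),\qquad \zeta_a=V_i\pa_a\eta^i .
\]
Then $X^*(H\bu_\flat)=\tau_0\phi(\zeta_ady^a-ds)$. Since particles are conserved, $\dv\bT=0$ is equivalent to $\iota_\bu d(H\bu_\flat)=0$, that is, to
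\begin{equation}\label{Ea}
E_a:=\pa_s(\phi\zeta_a)+\pa_a\phi=0 .
\end{equation}
The action $-\int\rho\,d\mathrm{vol}_\bg$ is a constant multiple of $\int\mathfrak L\,dy\,ds$, where
\[
\mathfrak L=e^sw^\alpha\Lambda,\qquad \Lambda=-N\big(1+\mathsf e(c^2w\cJ^{-1/\alpha})\big)=-N-c^2w\Lambda_1 .
\]
The function $\Lambda_1$ is smooth, and equals $\mathsf e'(0)N\cJ^{-1/\alpha}$ when $c^2w=0$. The Euler--Lagrange expression, divided by $e^sw^\alpha$, is
\begin{equation}\label{EL}
\cE_i=(\pa_s+1)\Lambda_{v^i}-c^2w^{-\alpha}\pa_a\big(w^{\alpha+1}(\Lambda_1)_{\pa_a\eta^i}\big)-\Lambda_{\eta^i}.
\end{equation}
The last term includes the derivative of the metric, and so it depends on $P$. Direct differentiation gives
\[
\pa_a\eta^i\,\mathfrak L_{v^i}=w^\alpha\phi\zeta_a,\qquad
\pa_a\eta^i\,\mathfrak L_{\pa_b\eta^i}=\delta_a^b(\mathfrak L+w^\alpha\phi),\qquad
\pa\mathfrak L/\pa(w^\alpha)=-\phi ,
\]
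and therefore
\begin{equation}\label{EcE}
E_a=e^s\pa_a\eta^i\,\cE_i .
\end{equation}

We next write the conservation of vorticity. Let
\begin{gather*}
D_a=\pa_a+\zeta_a\pa_s,\qquad \widetilde D_af=\pa_af+\pa_s(\zeta_af),\\
\mathsf m_{ij}=N^{-2}g_{ij}+V_iV_j,\qquad M_{aj}=\pa_a\eta^i\,\mathsf m_{ij}.
\end{gather*}
Define
\[
B_{ab}=\phi(D_a\zeta_b-D_b\zeta_a)-\omega_{ab}(y),
\]
where $\omega$ is fixed by the data so that $B=0$ at $s=0$. The first term equals $\pa_a(\phi\zeta_b)-\pa_b(\phi\zeta_a)+\zeta_aE_b-\zeta_bE_a$. Hence, for any flow and any metric,
\begin{equation}\label{dB}
\pa_sB_{ab}=\widetilde D_aE_b-\widetilde D_bE_a .
\end{equation}
Since $\pa V_i/\pa v^j=N^{-2}g_{ij}+2V_iV_j$ and the terms $\pa_a\pa_b\eta$ cancel,
\begin{equation}\label{curl}
D_a\zeta_b-D_b\zeta_a=M_{bj}D_av^j-M_{aj}D_bv^j+R_{ab}(\eta,\nabla\eta,v,U),
\end{equation}
where $R$ is smooth and vanishes for $v=0$, $U=0$. The reduced fluid equation is
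\begin{equation}\label{F}
\cF_j:=(\pa_s+\kappa)\cE_j-\lambda w^{-\alpha}\widetilde D_a\big(c^2w^{\alpha+1}e^{-s}M_{bj}B_{ab}\big)=0 .
\end{equation}
Note that $(\pa_s+\kappa)c^2=c^2\pa_s$.

Equation \eqref{F} is of second order in $v$, and its principal part is symmetric. Indeed, the first term contributes the Hessian of $\Lambda$ in $(v,\nabla\eta)$. By \eqref{curl}, the second term contributes the quadratic form $\frac\lambda2c^2wHN\sum_{a,b}|M_{bj}D_az^j-M_{aj}D_bz^j|^2$ in the variation $z$ of $v$.

Divide the spatial principal form by $c^2w$, and evaluate it at $\eta=\mathrm{id}$, $v=0$, $U=0$, $c=0$. With $\Xi_a^j=\pa_az^j$, the result is
\begin{equation}\label{A}
\mathsf A(\Xi,\Xi)=\frac{\mathsf e'(0)}{\alpha}(\det\hb)^{-\frac1{2\alpha}}\Big(\tr\Xi^2+\frac1\alpha(\tr\Xi)^2\Big)+\frac\lambda2\sum_{a,b}|\hb_{bj}\Xi_a^j-\hb_{aj}\Xi_b^j|^2 .
\end{equation}
The first term is positive definite on $\hb$-symmetric matrices, and these form the kernel of the second term. We fix $\lambda$ so large that $\mathsf A$ is positive definite on $\overline\Omega$.

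\subsubsection{Recovery of the Euler equations}
\begin{prop}\label{p:prop}
Let $v\in\cX^{1+\nu}$ and $U\in\cH^{1+\nu}$ be small. If $\cF=0$ for $s\ge0$, and $E$ and $B$ vanish at $s=0$, then $E=0$ for $s\ge0$.
\end{prop}

\begin{proof}
Write $E_b=M_{bj}Y^j$, so that $\cE=e^{-s}\mathsf mY$ by \eqref{EcE}. On a finite time interval $\eta$ is of class $\cB^{2+\nu}$, so $Y$, $B$, $M$, $\zeta$ and their first derivatives are bounded. By \eqref{dB},
\[
B_{ab}M_{bj}D_aY^j=\tfrac14\pa_s|B|^2+O(|B||Y|).
\]
Multiply \eqref{F} by $w^\alpha Y^j$ and integrate by parts over $\Omega$. The factor $w^{\alpha+1}$ removes the boundary term. We find that
\[
\int_\Omega e^{-s}w^\alpha\Big(\tfrac12\mathsf m(Y,Y)+\tfrac\lambda4c^2w|B|^2-\lambda c^2w\,\zeta_aB_{ab}M_{bj}Y^j\Big)dy
\]
has $s$-derivative at most $C\int w^\alpha(|Y|^2+c^2w|B|^2)$. Since $c\zeta$ is small, the two integrals are equivalent on that interval. Gronwall's inequality gives $Y=0$.
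\end{proof}

\section{The conormal spaces and their properties}\label{s:spaces}

A bound for an operation $f\mapsto u$ which is linear in $f$ and depends on functions $q$ is \emph{tame} if
\[
\|u\|_k\le C_k\big(\|f\|_{k+d}+\|q\|_{k+d}\|f\|_d\big)
\]
for all $k$, with a fixed $d$, when $\|q\|_d$ is bounded. Finite compositions of tame operations are tame. From now on, each statement that a function belongs to one of our spaces includes a tame bound which is uniform in $\varepsilon\le1$. For products and compositions such bounds follow from the Leibniz rule and interpolation in $k$. We say that a function \emph{decays} if its bounds hold with the factor $e^{\mu s}$.

\begin{prop}\label{p:sp}
The following hold on $\Omega$. The same holds for the $\cH$ spaces, and a product decays if one of its factors does.
\begin{enumerate}
\item[(a)] $\cB^\beta$ decreases as $\beta$ increases. A function with finite norms away from $\pa\Omega$ lies in $\cB^\beta$ if and only if $\nabla f\in\cB^{\beta-1}$.
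\item[(b)] If $f\in\cB^\beta$ and $\beta\ne0$, then $|Z^If|\lesssim r^{\min(\beta,0)}$. If $0<\beta<1$, then $f$ has a smooth trace on $\pa\Omega$, and $|Z^I(f-f|_{r=0})|\lesssim r^\beta$ in the collar.
\item[(c)] Let $C\in\cB^\nu$ and $u\in\cB^\beta$, where $0\neq\beta\le\nu$. Then $Cu\in\cB^\beta$. If $C|_{r=0}=0$, then $Cu\in\cB^{\min(\beta+\nu,\nu)}$.
\item[(d)] Let $\varpi=1$ or $\varpi=c^2$, and let $1\ne\beta\le1+\nu$. Suppose that
\[
(C,\varpi u)\in\cB^\nu\times\cB^\beta\qquad\text{and}\qquad(\varpi C,u)\in\cB^{1+\nu}\times\cB^{\beta-1}.
\]
Then $\varpi Cu\in\cB^\beta$. If $C|_{r=0}=0$, then $\varpi Cu\in\cB^{\min(\beta+\nu,1+\nu)}$. The product decays if one member of each pair does.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) follows from Hardy's inequality and the fact that $r\nabla$ is tangent to $\pa\Omega$. For $\beta<0$, part (b) is the Sobolev inequality in the variables $(\log r,y')$. For $\beta>0$ we integrate the resulting bound for $\pa_rf$. Part (c) follows from (a), (b) and $\nabla(Cu)=C\nabla u+u\nabla C$. For (d), write
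\[
\nabla^2(\varpi Cu)=C\,\nabla^2(\varpi u)+2\nabla C\,\nabla(\varpi u)+u\,\nabla^2(\varpi C).
\]
The factors $\nabla C$ and $\nabla^2(\varpi C)$ lie in $\cB^{\nu-1}$, while $\nabla(\varpi u)$ and $u$ are $O(r^{\min(\beta-1,0)})$. In the first term, $C$ is $O(1)$, or $O(r^\nu)$ if its trace vanishes. Now apply (a) twice.
\end{proof}

The same computations show that a smooth function $\Psi$ acts on $\cB^\nu$ and on $\cB^{1+\nu}$. They also show that $c^2\Psi(q)\in\cH^{1+\nu}$ whenever $q\in\cB^\nu$ and $c^2q\in\cH^{1+\nu}$. The space $\cH^\nu(\HH)$ consists of the functions of class $\cH^\nu$ on each side of $\pa\Omega$ whose traces agree, so it is an algebra. Since $\mu<\kappa$,
\begin{equation}\label{int}
z\in\cX^\beta,\quad \xi=\int_{-1}^sz\qquad\Longrightarrow\qquad \xi\in\cB^\beta,\quad c^2\xi\in\cH^{\beta+1}.
\end{equation}

Our spaces have smoothing operators which preserve vanishing for $s\le s_0$. To construct them, use a uniformly locally finite partition of unity. In a chart the fields $Z$ can be replaced by four commuting fields, which are $\pa_s,\pa_{y'},r\pa_r$ at the boundary. For small $t\in\R^4$ their joint flow $\mathcal T_t$ is bounded on all the spaces, uniformly in $\varepsilon$. Let $\varphi$ be a Schwartz function with integral one and vanishing higher moments, supported where $\mathcal T_t$ uses only earlier times. With a cutoff $\chi$ equal to one near $0$, put
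\[
S_j=\int\chi(t)\,2^{4j}\varphi(2^jt)\,\mathcal T_t\,dt .
\]
Integration by parts and Taylor's formula give the usual smoothing inequalities. The identity $1=S_0^2+\sum_{j\ge1}(S_j+S_{j-1})(S_j-S_{j-1})$ in each chart shows that the spaces are tame in the sense of \cite{Ha}.

\begin{thm}[Nash--Moser]\label{t:NM}
Let $\Phi$ be a smooth tame map from a ball $\{\|u\|_d<\delta_0\}$ in a tame Fr\'echet space to a tame Fr\'echet space. Suppose that every $\Phi'(u)$ is invertible, and that $(u,f)\mapsto\Phi'(u)^{-1}f$ is continuous and tame.
\begin{enumerate}
\item[(a)] Near each point, $\Phi$ has a smooth tame inverse \cite[II.3.1.1 and III.1.1.1]{Ha}.
\item[(b)] Suppose that the tame bounds for $\Phi,\Phi',\Phi''$ and $(\Phi')^{-1}$ hold on the whole ball with loss $d$. Then $\Phi$ has a zero in the ball if $\|\Phi(0)\|_{k_1}\le\delta_1$. Here $k_1$ depends only on $d$, and $\delta_1>0$ depends only on $\delta_0$ and on finitely many of the tame and smoothing constants \cite{SR}.
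\end{enumerate}
\end{thm}

In our applications, continuity of the inverse follows from its tame bounds and the resolvent identity.

\section{Energy estimates}\label{s:energy}

We treat two cases together. In each of them, $\|\cdot\|$ and $\dv$ refer to the stated measure.
\begin{itemize}
\item[(G)] The domain is $\HH$ with its volume, $\ell=1$, and $L_0$ is the operator \eqref{LG}.
\item[(F)] The domain is $\Omega$ with the measure $w^{\alpha'}dy$ for some $\alpha'>0$, $\ell=c\sqrt w$, and
\[
L_0u=\hb(\pa_s+\kappa)(\pa_s+1)u-\dv(\ell^2\mathsf A\nabla u).
\]
\end{itemize}
Put $\bD u=(u,\pa_su,\ell\nabla u)$ and $\bD^*F=F_1-\pa_sF_2-\dv(\ell F_3)$. We consider
\begin{equation}\label{L}
Lu:=L_0u+\bD^*(A\,\bD u)=\bD^*F,\qquad u=0,\ F=0\ \text{ for } s\le-1 .
\end{equation}

\begin{con}\label{ass}
The block $(A_{ij})_{i,j\ge2}$ of $A=(A_{ij})_{1\le i,j\le3}$ is symmetric. The quantities
\[
|A|_k=\sum_{|I|\le k}\sup\big(|Z^IA|+e^{\mu s}|Z^I\pa_sA|+e^{\mu s}|Z^IA_{23}|\big)
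\]
are finite, and $|A|_0$ is small.
\end{con}

With $[F]=\|F\|+\|\pa_sF_2\|+\|\pa_sF_3\|$, define
\begin{align*}
\sE_k(u,T)&=\sup_{s\le T}e^{\mu s}\sum_{|I|\le k}\|\bD Z^Iu(s)\|,\\
\sN_k(F,T)&=\sup_{s\le T}\int_{-1}^se^{-\mu(s-t)}e^{\mu t}\sum_{|I|\le k}[Z^IF](t)\,dt .
\end{align*}
Up to a constant, $\sN_k$ is bounded both by the supremum and by the integral of $e^{\mu t}\sum[Z^IF]$. We write $x_k\preceq y_k$ if
\[
x_k\le C_k\sum_{i\le k}(1+\mathfrak a_{k-i+d})\,y_i ,
\]
where $\mathfrak a_m$ is the norm of order $m$ of the coefficients involved and $\mathfrak a_d$ is bounded. By interpolation this relation is transitive, and it implies a tame bound. We say that $u$ has \emph{finite energy} if every $\|\bD\pa_s^ju\|$ is locally bounded in time.

\begin{lem}\label{l:en}
Under Assumptions \ref{ass}, equation \eqref{L} has a unique solution of finite energy, and
\begin{equation}\label{en}
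\sE_k(u,T)\preceq\sN_k(F,T)
\end{equation}
uniformly in $T$. The same estimate holds for the pairs $(u,\pa_su)$ and $(F,\pa_sF)$.
\end{lem}

\begin{proof}
In case (F), Hardy's inequality shows that $C_0^\infty(\Omega)$ is dense for the norm $\|u\|+\|\ell\nabla u\|$. Thus no boundary condition is needed, and we may integrate by parts.

\emph{The basic estimate.} Write $L_0=\hb(\pa_s^2+d_0\pa_s)+\mathcal Q$, where $d_0=2$ or $1+\kappa$. In case (G), $\hb$ stands here for the identity. The form $\mathcal Q(u)$ is equivalent to $\|u\|^2+\|\ell\nabla u\|^2$. It is at least $\min(1,\kappa)\|u\|_\hb^2$, and for fixed $u$ it does not increase with $s$. Let
\[
\mathfrak e=\tfrac12\|\pa_su\|_\hb^2+\tfrac12\langle u,\pa_su\rangle_\hb+\tfrac{d_0}4\|u\|_\hb^2+\tfrac12\mathcal Q(u)\simeq\|\bD u\|^2 .
\]
We fix $\mu=\mu(\gamma)$ so small that
\[
\langle L_0u,\pa_su+\tfrac12u\rangle\ge\mathfrak e'+(d_0-\tfrac12)\|\pa_su\|^2_\hb+\tfrac12\mathcal Q(u)\ge\mathfrak e'+5\mu\mathfrak e .
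\]
In $\langle\bD^*A\bD u,\pa_su+\frac12u\rangle$, the two terms containing both $\pa_su$ and $\nabla\pa_su$ cancel by symmetry. The rest has the form $\frac d{ds}O(|A|_0\mathfrak e)+O(|A|_0\mathfrak e)$. Finally,
\[
\langle\bD^*F,\pa_su+\tfrac12u\rangle=\tfrac d{ds}\langle F_3,\ell\nabla u\rangle+O([F]\,\|\bD u\|).
\]
It follows that
\[
\|\bD u(s)\|^2\lesssim\|F_3(s)\|^2+\int_{-1}^se^{-4\mu(s-t)}[F]\,\|\bD u\|\,dt .
\]
Since $e^{\mu s}\|F_3(s)\|\lesssim\sN_0(F,s)$, this proves \eqref{en} for $k=0$, and uniqueness.

\emph{Higher derivatives.} We use induction on $k=|I|$ and, for fixed $k$, on the number of spatial fields in $Z^I$. Apply $Z^I$ to \eqref{L}. In case (F), replace each of its $j$ factors $\pa_s$ by $\pa_s+\kappa$. The logarithmic derivatives of $\ell$ and of the measure along $Z$ are smooth, so the commutators again have the form $\bD^*(\cdots)$. Most of them are controlled by the $\sE_i$ with $i<k$. The exceptions arise when exactly one factor acts on a principal coefficient or weight. They are of three kinds.

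First, this factor may be spatial. Then the source norm $[\,\cdot\,]$ of the term is bounded by $\|\bD\pa_sZ^{I'}u\|$ and lower terms, with $|I'|=k-1$. There is one spatial field fewer, so this has already been estimated.

Second, the factor may be temporal, and produce $\pa_sA$, $A_{23}$ or $A_{32}$. These decay, so the contribution is at most $C_k\int_{-1}^Te^{-\mu t}\sE_k(u,t)\,dt$.

Third, in case (F) there is the term $j\kappa(\hb-A_{22})\pa_sZ^Iu$ on the left side. No term comes from $\ell^2$, because $(\pa_s+\kappa)\ell^2=\ell^2\pa_s$. As $\hb-A_{22}$ is positive, the product of this term with the multiplier is at least $-C_k\|Z^Iu\|^2$. For $j\ge1$ the function $Z^Iu$ is controlled by $\sE_{k-1}$.

Gronwall's inequality now gives \eqref{en}, with no further smallness of $A$. The same induction applies to the products $\pa_sZ^I$, and gives the last assertion.

\emph{Existence.} The estimates for $\pa_s^ju$ hold for the Galerkin approximations, so there is a solution of finite energy. Its spatial $Z$-derivatives exist by the same induction, applied to difference quotients along the flows of the fields.
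\end{proof}

\begin{cor}\label{c:mem}
Let $\mathcal K$ be linear, with $\sN_k(\mathcal Ku,T)\preceq\int_{-1}^Te^{-\mu t}\sE_k(u,t)\,dt$. Then $Lu=\bD^*(F+\mathcal Ku)$ has a unique solution of finite energy, and it satisfies \eqref{en}.
\end{cor}

\begin{proof}
By Lemma \ref{l:en} this is a Volterra equation with an integrable kernel. The Picard iterates converge in each norm $\sE_k$. Gronwall's inequality and induction on $k$ give the estimate.
\end{proof}

All these solution operators are \emph{causal}: the solution for $s\le T$ depends only on the coefficients and sources for $s\le T$.

\section{The iteration process}\label{s:iter}

\begin{thm}\label{t:red}
Under the assumptions of Theorem \ref{t:main} there are small $v\in\cX^{1+\nu}$ and $G\in\cH^{1+\nu}(\HH)$, equal to $(v_0,G_0)$ for $s\le0$, such that $\cI=0$ and $\cF=0$ for $s\ge0$. For $s\geq0$ we also have $P\in\cH^{1+\nu}(\HH)$. The solution is unique on each finite time interval.
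\end{thm}

We divide the proof into six steps.

\medskip\noindent\textbf{Step 1. The metric generated by a given flow.}
Here all functions vanish for $s\le-1$. By Section \ref{s:spaces}, $\cI$ is a smooth tame function of $v\in\cH^{1+\nu}(\Omega)$, $G\in\cH^{1+\nu}(\HH)$ and the parameters $(\theta,\sigma,\varepsilon)$, with values in $\cH^{\nu-1}(\HH)$. It vanishes at the origin.

Near the origin, $\pa_G\cI$ is an operator \eqref{L} of type (G). Assumptions \ref{ass} hold, because the principal part is scalar and its mixed coefficients vanish with $v$ and $G$. Any $f\in\cH^{\nu-1}$ can be written as $\bD^*F$ by integrating in $r$ from $r=0$ in the collar. So Lemma \ref{l:en} solves $\pa_G\cI\,\psi=f$, and $Z^I\psi\in H^1$ for all $I$. In particular $\psi\in\cH^\nu$. In the collar the equation reads
\[
\pa_r\Big(C\pa_r\psi+\sum_{|I|\le1}C_IZ^I\psi\Big)=f+\sum_{|I|\le1}Z^I(C_I'\,\bD\psi).
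\]
The coefficients are of class $\cB^\nu$ across the boundary, and $|C|$ is bounded below. The right side lies in $\cH^{\nu-1}$, so the bracket lies in $\cH^\nu$. Hence $\psi\in\cH^{1+\nu}$.

We apply Theorem \ref{t:NM}(a), carrying $v$ and the parameters along as extra components. The equation $\cI=f$ then has a unique small solution $G=\mathcal G(v,f)$, which is smooth and tame in all arguments. The map $\mathcal G$ is causal, as we see by integrating its derivative along segments.

Let $f_0=\cI(v_0,G_0)$ for $s\le0$ and $f_0=0$ for $s\ge0$. By compatibility $f_0\in\cH^{\nu-1}$. From now on
\[
v=v_0+v',\qquad v'\in\cX^{1+\nu},\quad v'=0\ \text{ for }s\le0,\qquad G=\mathcal G(v,f_0).
\]
Then $G=G_0$ for $s\le0$, and $\cI=0$ for $s\ge0$.

For $s\ge0$ the metric has one more derivative. The images under $X$ of the level sets of $r$ are timelike. Hence all second derivatives of $h$ are determined by the tangential derivatives of $P$ and by the wave equation. In the collar this gives
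\begin{equation}\label{ode}
\pa_rU=\Psi\big(y,\eta,\nabla\eta,v,c^2;\ U,ZU,\sigma e^{-s}r_+^\alpha,(\theta,\pa\theta)\circ X\big),
\end{equation}
where $\Psi$ is smooth and vanishes when the arguments after the semicolon vanish. For arbitrary $(\eta,G)$ the two sides differ by a multiple of $\cI$. We know that $U\in\cH^\nu$, and $\nu<\alpha$. So the right side lies in $\cH^\nu$, and $U\in\cH^{1+\nu}$ is a smooth tame function of $v'$.

\medskip\noindent\textbf{Step 2. The fluid map and its derivative.}
By a \emph{coefficient} we mean a smooth function of $y$, $c^2$, $e^{-s}\omega$, and of $\eta,\nabla\eta,U$ and finitely many of their $s$-derivatives. Step 1, \eqref{curl} and \eqref{int} show that every coefficient satisfies
\begin{equation}\label{coef}
C\in\cB^\nu,\qquad\pa_sC\in\cH^\nu,\qquad c^2C\in\cH^{1+\nu}.
\end{equation}
The operator $w^{-\alpha}\pa_aw^{\alpha+1}=w\pa_a+(\alpha+1)(\pa_aw)$ is tangential. Hence $\cF$ is the sum of terms $c^2\mathsf TC$, with $\mathsf T$ a smooth tangential operator, and of the part coming from $-N$ in $\Lambda$. This last part contains neither $\nabla\eta$ nor $\omega$, and it vanishes when $v=0$ and $U=0$. Thus $\cF\in\cH^{1+\nu}$.

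By compatibility $E$ vanishes to infinite order at $s=0$. By \eqref{dB} so does $B$, and therefore so does $\cF$. Consequently
\[
\Phi(v')=1_{\{s\ge0\}}\cF
\]
is a smooth tame map between the subspaces of $\cX^{1+\nu}$ and $\cH^{1+\nu}(\Omega)$ of functions vanishing for $s\le0$. Moreover,
\begin{equation}\label{Phi0}
\|\Phi(0)\|_{1+\nu,k}\le C_k(\varepsilon+\sigma+\mathcal S_{k+d}).
\end{equation}

Let $z$, $\xi=\int_0^sz$ and $\dot U=(\dot G,\dot P)$ be variations of $v$, $\eta$ and $U$. In the notation of case (F) with $\alpha'=\alpha$,
\begin{equation}\label{dF}
\dot\cF=L_0z+\bD^*(A\,\bD z)+\bD^*\big(A'(\xi,\ell\nabla\xi)\big)+\bD^*F(\dot U).
\end{equation}
All matrix entries here are sums of coefficients times nonnegative powers of $\ell$, and the following hold.
\begin{enumerate}
\item[(i)] $A$ satisfies Assumptions \ref{ass}.
\item[(ii)] $A'$ decays.
\item[(iii)] $F_2$ and $F_3$ are linear in $\dot G,\pa_s\dot G,\dot P$. The entry $F_1$ may also contain $\pa_s\dot P$.
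\end{enumerate}
To check this, let $\dot\Lambda_v$ denote the variation of $\Lambda_v$, and similarly for the other terms of \eqref{EL}. Then
\[
(\pa_s+\kappa)\dot\cE=\pa_s(\pa_s\dot\Lambda_v)+(1+\kappa)\pa_s\dot\Lambda_v+\kappa\dot\Lambda_v-\dv\big(\ell^2\pa_s(\dot\Lambda_1)_{\nabla\eta}\big)-(\pa_s+\kappa)\dot\Lambda_\eta .
\]
Every derivative of $\Lambda$ with respect to $\nabla\eta$ carries the factor $\ell^2$. Together with \eqref{curl}, this gives \eqref{dF} and (iii). The symmetry in (i) was shown in Section \ref{s:red}. The entry $A_{23}$ contains a factor $\ell$, and $A$ is small by the choice of $L_0$ and \eqref{A}. Each term of $A'$ contains a factor $\ell$, or contains the $s$-derivative of a coefficient, or vanishes when $v,U,\omega$ vanish identically. This proves (ii).

When \eqref{dF} is written out, its terms are of two types:
\begin{equation}\label{types}
\begin{aligned}
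&\pa_s^i(C\,\pa_s^ju),&&u\in\{z,\xi,\dot U\},&&C\in\cB^{1+\nu},\text{ decaying if }u=\xi;\\
&c^2\,\mathsf T(C\,\pa_s^ju),&&u\in\{z,\xi,\dot U,\nabla z,\nabla\xi\},&&C\text{ as in \eqref{coef}}.
\end{aligned}
\end{equation}
In the collar, where $w=r$, we have
\begin{equation}\label{normal}
\dot\cF=-c^2(r\pa_r+\alpha+1)(\mathsf a\,\pa_rz+\mathsf a'\,\pa_r\xi)+\text{terms in }Z^Iz,\ Z^I\xi,\ Z^I\dot U .
\end{equation}
The matrix $\mathsf a$ is positive definite. The matrix $\mathsf a'$ and the coefficients of $Z^I\xi$ decay.

\medskip\noindent\textbf{Step 3. Solution of the linearized system with finite energy.}
Put $\hat\xi=(\nabla\eta)^{-1}\xi$, and let $\psi$ be the variation of $h$, composed with $X$. Then
\begin{equation}\label{good}
\dot G=\psi+\hat\xi\cdot\nabla G,\qquad \dot P=\big(\pa(\psi\circ X^{-1})\big)\circ X+\hat\xi\cdot\nabla P .
\end{equation}
With $h$ held fixed, the variation of the density $J\,\mathcal P(h)\circ X$ is $\dv(\hat\xi\,J\,\mathcal P(h)\circ X)$. This is the chain rule for smooth functions. Because of the divergence form, it extends by approximation to our spaces as an identity of distributions. The field equations hold exactly for $s\ge0$, so
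\begin{equation}\label{psi}
\pa_G\cI\,\psi=-\dv(\hat\xi\,\Sigma)+\sigma e^{-s}w^\alpha\,C\cdot(\xi,z,\ell^2\nabla\xi),\qquad \ell=c\sqrt w,
\end{equation}
with a coefficient $C$. Here we used that $\Theta_0$ does not contain $\nabla\eta$. The right side is supported in $\overline\Omega$ and carries the weight $w^\alpha$.

For any $z$ with finite norms $\sE_k$ we now \emph{define} $\psi$ by \eqref{psi} and Lemma \ref{l:en}, and then $\dot U$ on $\Omega$ by \eqref{good}. For $z\in\cX^{1+\nu}$ these are the actual variations, by uniqueness. Put
\[
y_k(T)=\int_0^Te^{-\mu t}\sE_k(z,t)\,dt .
\]
Since $\ell$ decreases in time, $\|Z^I(\xi,\ell\nabla\xi)(s)\|\lesssim y_k(s)$ for $|I|\le k$. Write the right side of \eqref{psi} as $\bD^*F$ in case (G). Its entry $F_3$ involves only $\xi$. Therefore
\[
[F]+[\pa_sF]\lesssim e^{-s}\big(\|(\xi,\ell\nabla\xi)\|+\|\bD z\|\big),
\]
with the norms of case (F) on the right, and likewise after applying $Z^I$. By Lemma \ref{l:en},
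\[
\sE_k\big((\psi,\pa_s\psi),T\big)\preceq y_k(T).
\]
The functions $\nabla G$ and $\nabla P$ decay, together with their $Z$-derivatives. So (iii) and \eqref{good} give
\[
[F(\dot U)]\lesssim\|\bD(\psi,\pa_s\psi)\|_{L^2(\HH)}+e^{-\mu s}\big(\|\xi\|+\|\bD z\|\big),
\]
and likewise after applying $Z^I$. With (ii), this shows that the last two terms of \eqref{dF} satisfy the hypothesis of Corollary \ref{c:mem}. Hence, for $f\in\cH^{1+\nu}$ vanishing for $s\le0$, the equation $\dot\cF=f$ has a unique solution of finite energy, and
\begin{equation}\label{start}
z,\ \dot U\in\cH^{\beta_0},\qquad\text{where}\quad\beta_j:=\tfrac12(j-\alpha-1).
\end{equation}

Inside $\Omega$ all functions are smooth, and \eqref{psi} says that $\dot\cI=0$. So the linearization of \eqref{ode} holds:
\begin{equation}\label{dode}
\pa_r\dot U=C_*\pa_r\xi+\sum_{|I|\le1}\big(C_IZ^I\dot U+C'_IZ^I\xi\big),\qquad C_I\in\cB^\nu,\quad C_*,C_I'\in\cH^\nu .
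\end{equation}

\medskip\noindent\textbf{Step 4. Normal derivatives.}
We now show that $z\in\cX^{1+\nu}$.

\begin{lem}\label{l:gain}
Let $\beta\ge\beta_0$, and let $z$ have finite energy and solve an equation of the form \eqref{normal} with $z,\dot U,\dot\cF\in\cH^\beta$. Suppose that $\beta<0$, or that the coefficients are smooth up to the boundary. Then $z\in\cX^\beta$.
\end{lem}

\begin{proof}
In both cases the coefficients are multipliers of $\cH^\beta$. Let $W=c^2(\mathsf a\pa_rz+\mathsf a'\pa_r\xi)$. Then $f_1=(r\pa_r+\alpha+1)W$ lies in $\cH^\beta$. Finite energy excludes the homogeneous solution $r^{-\alpha-1}$, so
\[
W(r)=\int_0^1t^\alpha f_1(tr)\,dt .
\]
Dilation by $t$ has norm $O(t^{\beta_0})$ on $\cH^\beta$, and $\alpha+\beta_0>-1$. Thus $W\in\cH^\beta$. The function $q=c^2\pa_r\xi$ solves
\[
\mathsf a(\pa_s+\kappa)q+\mathsf a'q=W
\]
with zero initial value. Since $\mathsf a'$ decays and $\kappa>\mu$, Gronwall's inequality gives $q\in\cH^\beta$. Hence $c^2\pa_rz=(\pa_s+\kappa)q\in\cH^\beta$.
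\end{proof}

Let $\chi(r)$ be a cutoff in the collar, equal to one near $r=0$. For a coefficient $C$ put
\[
C^\sharp=\chi\,C|_{r=0}+(1-\chi)C .
\]
Define $L^\sharp z$ from \eqref{dF} as follows. Keep $L_0$, replace every other coefficient $C$ by $C^\sharp$, and replace $\dot U$ by $\chi C_*|_{r=0}\,\xi$. The operator $L^\sharp$ has coefficients that are smooth up to the boundary. Freezing is linear and does not increase suprema, so (i), (ii) and \eqref{normal} are preserved. Thus Corollary \ref{c:mem} applies to $L^\sharp$. It also applies to the operator $L^\sharp_j$ obtained by taking $\alpha'=\alpha+j$ in all divergences.

\begin{lem}\label{l:frozen}
For $\beta_0\le\beta\le1+\nu$, the inverse of $L^\sharp$ maps $\cH^\beta$ to $\cX^\beta$.
\end{lem}

\begin{proof}
Fix an integer $m$ with $\beta_m>1+\nu$. We first prove the claim for $\beta=\beta_j$, $0\le j\le m$. The case $j=0$ follows from Corollary \ref{c:mem} and Lemma \ref{l:gain}.

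Let $j\geq1$ and $L^\sharp z=f\in\cH^{\beta_j}$. By induction $z\in\cX^{\beta_{j-1}}$. Since $\beta_{j-1}+1=\beta_j+\frac12$,
\begin{equation}\label{ind}
\pa_r^iz\ \ (i<j)\qquad\text{and}\qquad c^2\pa_r^jz,\ \ c^2\pa_r^j\xi\qquad\text{belong to }\cH^{\beta_j-j+\frac12}.
\end{equation}
The space $\cH^{\beta_j-j}$ is the one built on $L^2(w^{\alpha+j}dy)$. So \eqref{ind} shows that $z_j=\chi\pa_r^jz$ has finite energy for $\alpha'=\alpha+j$. Now apply $\chi\pa_r^j$ to \eqref{normal}, and use
\[
\pa_r^j(r\pa_r+\alpha+1)=(r\pa_r+\alpha+j+1)\pa_r^j .
\]
By \eqref{types}, every spatial derivative in $L^\sharp$ comes with the factor $c^2$. Hence $L_j^\sharp z_j-\chi\pa_r^jf$ is a sum of tangential derivatives of the functions in \eqref{ind}, with bounded coefficients, and of $\pa_r^i\xi$ for $i<j$, with decaying coefficients. It therefore lies in $\cH^{\beta_j-j}$. Corollary \ref{c:mem} gives $z_j\in\cH^{\beta_j-j}$, that is, $z\in\cH^{\beta_j}$. Lemma \ref{l:gain} completes the induction.

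For intermediate $\beta$ we may assume that $f$ is supported in the collar, since the rest of $f$ lies in $\cH^{\beta_m}$. Let $\pa_r^{-1}$ denote integration from the inner edge of the collar, and put
\[
\mathcal R=\chi\pa_r^m(L^\sharp)^{-1}\pa_r^{-m}.
\]
By Proposition \ref{p:sp}(a), $\mathcal R$ is tame on $\cH^{\beta_0-m}$ and on $\cH^{\beta_m-m}$. Both exponents are negative, so these spaces differ only by a power of $r$. Apply the three lines theorem to $e^{t^2}r^{-t}\mathcal Rr^t$, $t\in\mathbb C$. The Gaussian absorbs the powers of $|t|$ produced by the fields $Z$. We conclude that $\mathcal R$ is tame on $\cH^{\beta-m}$. Thus $z\in\cH^\beta$, and Lemma \ref{l:gain} gives $z\in\cX^\beta$.
\end{proof}

We return to the solution of Step 3. By \eqref{start} and Lemma \ref{l:gain}, the statement
\begin{equation}\label{ladder}
z\in\cX^\beta,\qquad\dot U\in\cH^\beta
\end{equation}
holds for $\beta=\beta_0$. Suppose that it holds for some $\beta<1+\nu$. If $\beta$ is an integer, lower it by $\nu/2$. Put $\beta'=\min(\beta+\nu,1+\nu)$.

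By \eqref{dode} and Proposition \ref{p:sp}(c), the $r$-derivative of $\dot U-\chi C_*|_{r=0}\,\xi$ lies in $\cH^{\beta'-1}$. Hence
\[
\dot U-\chi C_*|_{r=0}\,\xi\in\cH^{\beta'} .
\]
The difference $\dot\cF-L^\sharp z$ consists of smooth tangential operators applied to this function, and of terms \eqref{types} with $C-C^\sharp$ in place of $C$. Since $C-C^\sharp$ vanishes at $r=0$, these terms lie in $\cH^{\beta'}$ by Proposition \ref{p:sp}(d), \eqref{int} and \eqref{coef}. Thus $L^\sharp z\in\cH^{\beta'}$, and Lemma \ref{l:frozen} gives \eqref{ladder} for $\beta'$.

After finitely many steps we reach $\beta=1+\nu$. So $\Phi'(v')$ has a causal tame inverse from $\cH^{1+\nu}$ to $\cX^{1+\nu}$.

\medskip\noindent\textbf{Step 5. Existence.}
The preceding bounds hold on a fixed ball of functions $v'$, provided $\varepsilon$, $\sigma$ and one fixed norm of the data are small. Their loss $d$ does not depend on the data. The constant of order $k$ depends only on finitely many derivatives of $w$ and on $\mathcal S_{k+d}$. Choose $k_0$ so large that \eqref{small} controls all the constants needed in Theorem \ref{t:NM}(b), and the right side of \eqref{Phi0} for $k=k_1$. For small $\delta$ we obtain $v'$ with $\Phi(v')=0$. By shrinking the ball, and then $\delta$, we make the solution as small as we wish.

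\medskip\noindent\textbf{Step 6. Uniqueness.}
Suppose that a second solution agrees with $(v,G)$ for $s\le T$, where $T\ge0$. The difference vanishes to infinite order at $T$. Cut it off so that it is unchanged for $s\le T+t$ and zero for $s\ge T+2t$. This gives pairs $(\tilde v,\tilde G)$ which converge to $(v,G)$ in every norm as $t\to0$. For small $t$, local injectivity and causality in Step 1 show that $\tilde G=\mathcal G(\tilde v,f_0)$ for $s\le T+t$. Hence $\Phi(\tilde v-v_0)=0$ there. The local inverse of $\Phi$ from Theorem \ref{t:NM}(a) is also causal, so the two solutions agree for $s\le T+t$. This proves Theorem \ref{t:red}. \qed

\section{Proof of the main result}\label{s:proof}

Take the solution of Theorem \ref{t:red}. By Proposition \ref{p:prop} it satisfies the Euler equations inside the gas. The tensor $\bT$ is continuous and belongs to $W^{1,1}_{\rm loc}$, so $\dv_\bg\bT=0$ everywhere in the sense of distributions. Since $P\in\cH^{1+\nu}(\HH)$, the metric lies in $C^2\cap W^{3,1}_{\rm loc}$, and the contracted Bianchi identity holds.

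Apply this identity to \eqref{I}. It shows that the $C^1$ one-form $\Upsilon$ solves a linear homogeneous system with principal part $\Box_g$ and locally bounded coefficients. Its Cauchy data vanish by compatibility. Thus $\Upsilon=0$, and \eqref{EE} holds. Conversely, a solution of \eqref{EE} and \eqref{gauge} with the given data has $E=0$, and then $B=0$ by \eqref{dB}. So it solves the reduced system, and (a) follows.

The bounds in (b) follow from Proposition \ref{p:sp}(b). Since $v$ and $\nabla v$ are integrable in time, $\eta$ converges in $C^1$ to a map close to the identity. Hence $\cJ$ has a positive limit, and (c) follows from \eqref{lag} and \eqref{eos}.

Causal curves have bounded $\hb$-speed with respect to $s$, and $\hb$ is complete. So the slices of constant $s$ are Cauchy surfaces. Let $\mathbf x$ be a future directed causal geodesic of $\bg$, and let dots denote derivatives in an affine parameter. We may assume that $\delta_*$ is small. The formula for the Christoffel symbols of $e^{2s}g$ gives
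\[
\ddot s=-2\dot s^2-g(\dot{\mathbf x},\dot{\mathbf x})+O(\delta_*)\dot s^2\le-\big(1-O(\delta_*)\big)\dot s^2\le0 .
\]
On a bounded parameter interval the geodesic therefore stays in a compact set and has bounded velocity. So it is future complete. This proves Theorem \ref{t:main}. \qed

\begin{proof}[Proof of Corollary \ref{c:af}]
Outside $\Omega$ the slice $s=0$ is a hyperboloidal slice of the Schwarzschild metric \eqref{schw}. Choose a spherically symmetric spacelike hypersurface in that spacetime which leaves this slice to the past at a large radius $R_0$, and which is a static slice near infinity. Attach the Schwarzschild region between the two hypersurfaces to our solution. The metrics agree to infinite order at $s=0$. The result is a future development of asymptotically flat data on $\R^3$. A future causal geodesic either reaches $s\ge0$, or remains in the region $R\ge R_0>2M$ of Schwarzschild. In both cases it is complete.
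\end{proof}

\section{Appendix}

We prove Theorem \ref{t:data}. A function on $\overline\Omega$ is called \emph{flat} if it is smooth and vanishes to infinite order on $\pa\Omega$. We need the following case of a theorem of Isett, Mao, Oh and Tao \cite[Theorem 1.2]{IMOT}.

\emph{Consider the vacuum constraint operator, linearized at the Minkowski hyperboloid, on a convex domain $\Omega$. Every flat source which is orthogonal to the kernel of its adjoint is the image of a flat variation of the two fundamental forms.}

Their right inverse acts on the spaces $H^k_0(\Omega)$ for all $k$, and their star-shapedness assumption holds in Klein coordinates. The kernel of the adjoint is given by the ten Killing fields of Minkowski space \cite{Mo}.

\medskip\noindent\textbf{Step 1. The exterior.}
Consider the total momentum of the state $\eta=\mathrm{id}$, $v=v_*$ in Minkowski space. For $v_*=0$ it is a positive average of the normals over $\Omega$. By convexity it points into the open cone over $\Omega$, and this remains true for small $v_*$. Take its direction as the time axis. Its length has the form $M=\tau_0\sigma M_1$, with $M_1>0$ independent of $\sigma$.

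The Schwarzschild metric of mass $M$ is the Minkowski metric plus $\frac{2M}R(dt-dR)^2$. If $\varrho$ is the hyperbolic distance from the axis, this corresponds to
\begin{equation}\label{schw}
h^S=\frac{2\sigma M_1e^{-s-2\varrho}}{\sinh\varrho}(ds-d\varrho)^2 .
\end{equation}
We cut $h^S$ off near the axis, inside $\Omega$, and for $|s|\ge\frac12$. It decays like $e^{-3\varrho}$, so it is $O(\sigma)$ in $H^\infty$. Choose $\theta$ so that $\Upsilon(h^S)=0$.

In the metric $\bar g+h^S$, the equation $\cE=0$ can be solved for $\pa_sv$, and its coefficients are smooth on $\overline\Omega$. So the values $(\mathrm{id},v_*)$ at $s=0$ determine a formal solution $\eta^S$ in powers of $s$. Each Taylor coefficient of $\eta^S-\mathrm{id}$ is smooth and tends to zero with $(\varepsilon,\sigma,v_*)$.

\medskip\noindent\textbf{Step 2. A formal solution at the boundary.}
Treat $\varsigma=\sigma r^\alpha$ as an independent variable, with $r\pa_r\varsigma=\alpha\varsigma$. Let $\mathfrak R$ be the ring of formal power series in $(s,r,\varsigma)$ whose coefficients are smooth in $y'$ and $\sigma$. We seek
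\[
\eta=\eta^S+\xi^a\pa_a\eta^S,\qquad G=h^S\circ X+G',\qquad (\xi,G')=\sum_{i\ge1,\,j\ge0}r^{j+2}\varsigma^i\,(\xi_{ij},G'_{ij}).
\]
For any such series, $\cI\in\varsigma\mathfrak R$ and $E_r\in r\varsigma\mathfrak R$. The components $E_{y'}$ lie in $r^2\varsigma\mathfrak R$, because $\phi$ contains $\nabla\eta$ only with a factor $w$. We determine the terms by induction on $i$. Put $m=j+i\alpha>0$.

The coefficient of $r^j\varsigma^i$ in $\cI$ is an invertible multiple of $(m+2)(m+1)G'_{ij}$, plus terms of lower index $i$ and terms in $G'_{ij'}$ with $j'<j$. The $\xi_{ij'}$ do not occur, since $\mathcal P(h^S)=0$ near the boundary. This determines all $G'_{ij}$.

The $\xi_{ij}$ enter the coefficient of $\varsigma^i$ in $E$ through the linearization of \eqref{EcE} at $\eta^S$. The function $\Lambda_1$ depends on $\nabla\eta$ only through its determinant, which is linear in $\pa_r\eta$. Hence its Hessian in $\pa_r\eta$ is a positive multiple of $dr\otimes dr$. So the only term that lowers the power of $r$ acts on $\xi^r$ and appears in $E_r$. Its coefficient is an invertible multiple of $(m+2)(m+\alpha+2)$.

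We now proceed by induction on $j$. The coefficient of $r^{j+1}\varsigma^i$ in $E_r$ determines $\xi^r_{ij}$. The coefficient of $r^{j+2}\varsigma^i$ in $E_{y'}$ can then be solved for $\pa_s^2\xi_{ij}^{y'}$, because $\Lambda_{vv}$ is positive definite. We solve this equation in powers of $s$, with zero initial values.

Thus $\cI=0$ and $E=0$ as formal series. By the Bianchi identity, $\Upsilon\circ X\in r\varsigma\mathfrak R$ solves a homogeneous wave equation. Its lowest term would be multiplied by $(m+1)m\ne0$, so $\Upsilon=0$.

By Borel's lemma we realize $\eta^S$ as a smooth function. We realize $\xi$ and $G'$ as $r^2\varsigma$ times smooth functions of $(s,y,\varsigma,\sigma)$, supported in the collar. Put $\varsigma=\sigma r^\alpha$, and put $G'=0$ outside $\Omega$. Since $\nu<\alpha$, these functions have the regularity required in Definition \ref{d:data}. All Taylor coefficients at $s=0$ of the errors in \eqref{EE}, \eqref{gauge} and $\cE=0$ vanish outside $\Omega$. Inside they are flat, smooth in $\sigma$, and $O(\sigma)$.

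\medskip\noindent\textbf{Step 3. The constraints.}
Write the constraint error at $s=0$ as $\sigma\mathcal C_1+O(\sigma^2)$. Pair $\sigma\mathcal C_1$ with a Killing field of Minkowski space and integrate. The term of $h$ which is linear in $\sigma$ is $C^2$. By the divergence theorem, the result is therefore a multiple of the difference between the linearized surface charge of $h^S$ and the charge of the gas. This is zero for translations, by the choice of $M$ and of the axis. It is zero for Lorentz fields, because $v_*$ is balanced.

By the theorem quoted above, a flat $O(\sigma)$ change of the spatial components of $h$ and $\pa_sh$ at $s=0$ removes $\sigma\mathcal C_1$. The remaining error is flat and $O(\sigma^2)$. To remove it, replace $w$ by $w_\sigma=(1+f)w$ and $v|_{s=0}$ by $v|_{s=0}+f'$. At each point, the energy and momentum densities divided by $\sigma w^\alpha$ define a local diffeomorphism in $(f,f')$, uniformly on $\overline\Omega$. The error divided by $\sigma w^\alpha$ is flat and $O(\sigma)$. So the constraints can be solved exactly, with $f$ and $f'$ flat and $O(\sigma)$.

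\medskip\noindent\textbf{Step 4. The higher time derivatives.}
The spatial components of the first equation in \eqref{EE}, together with $\cE=0$, can be solved for $\pa_s^2h_{ij}$ and $\pa_s^2\eta$. We correct the Taylor coefficients of $h_{ij}$ and $\eta$ of order at least two successively, by flat $O(\sigma)$ functions, so that these equations hold to infinite order. By the Bianchi identity and the constraints, so do the remaining components of \eqref{EE}. The Taylor coefficients of $\Upsilon$ are flat and $O(\sigma)$, and we absorb them into $\theta$.

Finally we sum these corrections by Borel's lemma and cut off in $s$. A Borel sum can be chosen so that a given norm is bounded by finitely many of its coefficients, up to an arbitrarily small error. Hence \eqref{small} holds when $\varepsilon$ and $v_*$, and then $\sigma$, are small. This proves Theorem \ref{t:data}. \qed

\end{document}
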